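\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\usepackage{titlesec}

\titleformat{\section}{\normalsize\bfseries}{\thesection}{1em}{}
\titleformat{\subsection}{\normalsize\bfseries}{\thesubsection}{1em}{}

\theoremstyle{plain}
\newtheorem{PropSub}[subsection]{Proposition}
\newtheorem{LemSub}[subsection]{Lemma}
\newtheorem{CorSub}[subsection]{Corollary}
\newtheorem{ThmSub}[subsection]{Theorem}

\theoremstyle{definition}
\newtheorem{DefSub}[subsection]{Definition}
\newtheorem{ExaSub}[subsection]{Example}
\newtheorem{RemSub}[subsection]{Remark}

\DeclareMathOperator{\dom}{dom}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\covM}{\operatorname{cov}(\mathcal{M})}
\newcommand{\W}{\mathcal{W}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\subs}{\subseteq}
\newcommand{\lt}{\leqslant}
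\newcommand{\gt}{\geqslant}

\begin{document}

\title{\large \textbf{Bellow's problem on compact sets of measurable functions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove in ZFC that a pointwise compact set of measurable functions on a probability space is metrizable whenever no two of its members agree almost everywhere. This answers a question of A.~Bellow (Ionescu Tulcea), previously settled for special sets, for special measures, or under axioms such as the continuum hypothesis. We derive the answer from a dichotomy for arbitrary pointwise compact sets of measurable functions: either every sequence has a subsequence converging almost everywhere, or a single almost-everywhere equivalence class contains a compact set that maps onto an uncountable Cantor cube. It follows that, for compact $Y$, every $\tau$-additive probability measure on $C_p(Y)$ is Radon, which answers a question recorded by Fremlin, and that those of bounded support have barycentres obeying the Eilenberg-Moore laws.
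\end{abstract}

\section{Introduction}

Weak integration depends on the interplay of two topologies on measurable functions. Testing a vector-valued function against a compact set of functionals produces a set of scalar functions that is compact for \textit{pointwise convergence}, while the integrals of these functions are governed by \textit{convergence in measure}. The second topology cannot distinguish functions that agree almost everywhere. Our purpose is to show that, on pointwise compact sets, this is the only reason for which the two can differ.

Let $(X,\Sigma,\mu)$ be a probability space and let $K$ be a set of measurable real functions, compact in $\RR^X$. Call $K$ \textit{separated} if distinct members of $K$ always differ on a set of positive measure. \textit{Bellow's problem}, which originates in \cite{IT1,IT2}, asks whether a separated $K$ must be metrizable. It is recorded as open in \cite[463Z(a)]{F4} and discussed at length in \cite[\S 536]{F5}, and we know of no later solution. We prove that the answer is affirmative, with no hypothesis on the measure and no axiom beyond ZFC (\ref{thm:bellow}).

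In fact we prove a statement about every pointwise compact $K$, separated or not (\ref{thm:dichotomy}). If some sequence in $K$ has no subsequence converging almost everywhere, then $K$ has a compact subset $L$ whose members all agree almost everywhere and which admits a continuous surjection
$$L \longrightarrow \{0,1\}^{\covM}\;.$$
Here $\covM$ is the least number of meagre sets needed to cover the real line, an uncountable cardinal.

The problem can be restated in terms resembling those of Lucyshyn-Wright's algebraic theory of vector-valued integration \cite{LW}. In that theory every integral $\int h\;d\mu$ is reduced to the \textit{barycentre} of the direct image of $\mu$ along $h$, and in a Banach space both the measurable structure and the barycentre are determined by a separating family of functionals. There the family is the whole dual. We allow it to be any compact norming set, convex or not. The set $K$ above is such a set of functionals on $C(K)$, and evaluation is a map $X \rightarrow C(K)$ that is measurable for the sigma-algebra they generate. Bellow's problem then asks whether separation forces this map to have separable range, and so to be integrable when it is bounded. For the applications in \S\ref{sec:bary} we take from \cite{LW} the description of barycentres by functionals and the way of verifying the algebra laws. In that section we obtain an integral for every bounded continuous map into $C_p(Y)$, the space of continuous functions on a compact space $Y$ with the pointwise topology, against every $\tau$-additive probability measure. We also show that all such measures on $C_p(Y)$ are Radon, answering \cite[462Z]{F4}. We now describe the sources of the main proof.

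Bellow \cite{IT1,IT2} proved that a separated $K$ is metrizable if it is sequentially compact or convex. Fremlin's subsequence theorem \cite{F1} gives the same conclusion when $\mu$ is perfect. For general measures, Talagrand \cite{T1}, \cite[Chapter 12]{T3} obtained it under special axioms, the continuum hypothesis among them. His method, as presented in \cite[\S 536]{F5}, has two halves. A counterexample $K$ would have a closed subset mapping onto $\{0,1\}^{\omega_1}$. On the other hand, no closed subset of $K$ could map onto an infinite compact space without non-trivial convergent sequences. These facts contradict each other whenever a space of the latter kind exists with weight $\omega_1$. The first half extends to $\covM$ in place of $\omega_1$, by an observation about closed null sets found in \cite{BS}. Even so, the method does not decide the problem, since it is consistent that every compact space of weight at most $\covM$ is sequentially compact. This happens when $\covM$ is smaller than the splitting number, as in the Mathias model; see \cite{Bl}.

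Our proof keeps the outline of Talagrand's. We construct an independent family of pairs of closed subsets of $K$ (\S\ref{sec:indep}), and we lower the essential oscillation of a closed set by passing to a minimal subset (\S\ref{sec:osc}). Both steps adapt the arguments just cited. The second step is to be repeated $\omega_1$ times, and the difficulty is that the closed sets may shrink to a point at a limit stage. Excluding this was the role of the space without convergent sequences. What is new here is a construction (\S\ref{sec:words}) that excludes it without such a space. We index the independent pairs by functions drawn from Bartoszy\'nski's combinatorial description of $\covM$ \cite{Ba}, in such a way that any countable sequence of steps leaves $\covM$ of the pairs independent. Thus the number of independent pairs which the measure supplies is exactly the number which the iteration requires.

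\section{The setting: Compact sets of measurable functions}

\begin{DefSub} \label{def:setting}
Throughout, $(X,\Sigma,\mu)$ is a probability space, not necessarily complete, and $\NN = \{0,1,2,\dots\}$. A \textit{compact set of measurable functions} is a nonempty set $K$ of $\Sigma$-measurable functions $X \rightarrow \RR$ that is compact in the product topology of $\RR^X$. Topological terms applied to subsets of $K$ refer to this topology unless we say otherwise. We call $K$ \textit{separated} if any two members of $K$ that agree almost everywhere are equal. Convergence in measure is given by the pseudometric
$$\rho(f,f') := \int \min(1,|f - f'|)\;d\mu\;.$$
\end{DefSub}

\begin{RemSub} \label{rem:normalize}
Composition with a homeomorphism $\RR \rightarrow (0,1)$ carries $K$ homeomorphically onto a compact set of measurable functions with values in $[0,1]$. This does not affect equality almost everywhere. Nor does it affect convergence almost everywhere, because $\{f(x) \mid f \in K\}$ is compact for each $x$. In \S\ref{sec:indep} and \S\ref{sec:osc} we therefore assume that the members of $K$ take values in $[0,1]$.
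\end{RemSub}

The following is essentially the criterion of \cite{IT1}. We include its short proof.

\begin{PropSub} \label{thm:criterion}
Let $K$ be a compact set of measurable functions in which every sequence has a subsequence converging almost everywhere. Then $(K,\rho)$ is compact. If $K$ is also separated, then $\rho$ is a metric inducing the topology of $K$.
\end{PropSub}
\begin{proof}
If a sequence $(f_n)$ in $K$ converges almost everywhere and $f \in K$ is any of its cluster points, then $f(x) = \lim_n f_n(x)$ wherever this limit exists, so $\rho(f_n,f) \rightarrow 0$. Hence $(K,\rho)$ is sequentially compact, and so compact.

Let $K$ be separated, so that $\rho$ is a metric. We claim that the identity map $(K,\rho) \rightarrow K$ is continuous. Otherwise there are $f_n,f \in K$, $x \in X$ and $\varepsilon > 0$ with $\rho(f_n,f) \rightarrow 0$ and $|f_n(x) - f(x)| \gt \varepsilon$ for all $n$. Passing to a subsequence, we may assume that $f_n \rightarrow f$ almost everywhere. A cluster point $f' \in K$ then agrees with $f$ almost everywhere, yet $|f'(x) - f(x)| \gt \varepsilon$, contrary to separation. So the identity is a continuous bijection from a compact space to a Hausdorff space, and hence a homeomorphism.
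\end{proof}

\section{The cardinal: Evasive families}

\begin{DefSub} \label{def:evasive}
A \textit{slalom} is a sequence $\Phi$ of sets $\Phi(n) \subs \NN$ with $|\Phi(n)| \lt n+1$ for all $n \in \NN$. A function $g \in \NN^\NN$ \textit{avoids} $\Phi$ if $g(n) \notin \Phi(n)$ for every $n$. A set $F \subs \NN^\NN$ is \textit{evasive} if every slalom is avoided by some member of $F$. We denote by $\kk$ the least cardinality of an evasive set.
\end{DefSub}

\begin{LemSub} \label{thm:k_bounds}
The cardinal $\kk$ exists, and $\omega_1 \lt \kk \lt \cc$.
\end{LemSub}
\begin{proof}
The set $\NN^\NN$ is evasive. A countable set $\{g_n \mid n \in \NN\}$ is not, since none of its members avoids the slalom $\Phi(n) := \{g_n(n)\}$.
\end{proof}

\begin{RemSub} \label{rem:covM}
By a theorem of Bartoszy\'nski (\cite{Ba}; see \cite[\S 2.4]{BJ}), $\covM$ is the least cardinality of a set $F \subs \NN^\NN$ such that for each slalom $\Phi$ some $g \in F$ has $g(n) \notin \Phi(n)$ for all but finitely many $n$. Closing such a set under finite modifications makes it evasive, so $\kk = \covM$. We use this only to identify $\kk$. All the proofs below work directly from Definition \ref{def:evasive}.
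\end{RemSub}

The next lemma is the easy half of a result of Bartoszy\'nski and Shelah \cite{BS}.

\begin{LemSub} \label{thm:closed_null}
Let $\nu$ be a finite Borel measure on a compact metrizable space, and let $(N_j)_{j \in J}$ be closed $\nu$-null sets with $|J| < \kk$. Then $\bigcup_{j \in J} N_j$ has outer measure zero.
\end{LemSub}
\begin{proof}
Let $(U_m)_{m \in \NN}$ list the finite unions of members of a countable base. Given $\varepsilon > 0$, put $\varepsilon_n := \varepsilon\, 2^{-n-1}/(n+1)$. By outer regularity of $\nu$ and compactness of $N_j$, there is $g_j \in \NN^\NN$ such that
$$N_j \subs U_{g_j(n)} \quad\text{and}\quad \nu(U_{g_j(n)}) \lt \varepsilon_n \qquad\text{for all $n$}\;.$$
The set $\{g_j \mid j \in J\}$ is not evasive, so there is a slalom $\Phi$ that no $g_j$ avoids. The open set
$$\bigcup \{U_m \mid \text{$m \in \Phi(n)$ and $\nu(U_m) \lt \varepsilon_n$ for some $n$}\}$$
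therefore contains every $N_j$, and its measure is at most $\sum_n (n+1)\varepsilon_n = \varepsilon$.
\end{proof}

\section{Independent families from divergent sequences} \label{sec:indep}

\begin{DefSub} \label{def:free}
Let $K$ be a compact Hausdorff space, and let $(P_a^0,P_a^1)_{a \in A}$ be a family of pairs of disjoint closed subsets of $K$. A \textit{pattern} is a function $s$ from a subset $\dom s \subs A$ to $\{0,1\}$, and it is \textit{finite} if $\dom s$ is. We write
$$P[s] := \bigcap_{a \in \dom s} P_a^{s(a)}\;,$$
with $P[\emptyset] = K$. A closed set $L \subs K$ is \textit{free over} $B \subs A$ if $L$ meets $P[s]$ for every finite pattern $s$ with $\dom s \subs B$. The family is \textit{independent} if $K$ is free over $A$.
\end{DefSub}

\begin{LemSub} \label{thm:free_basic}
In the situation of \ref{def:free}, the following hold.
\begin{enumerate}
\item If $L$ is free over $B$, then $L$ meets $P[s]$ for every pattern $s$ with $\dom s \subs B$.
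\item If $(L_i)$ is a nonempty chain of closed sets and each $L_i$ is free over $B_i$, then $\bigcap_i L_i$ is free over $\bigcap_i B_i$.
\item If $L$ is free over $B$, then some closed subset of $L$ maps continuously onto $\{0,1\}^B$.
\end{enumerate}
\end{LemSub}
\begin{proof}
Statements (1) and (2) follow from the finite intersection property. For (3), send each point of the closed set $L \cap \bigcap_{a \in B}(P_a^0 \cup P_a^1)$ to the unique $s \in \{0,1\}^B$ for which it lies in $P[s]$. Each coordinate of this map is continuous, since its two fibres are closed, and the map is onto by (1).
\end{proof}

\begin{PropSub} \label{thm:indep}
Let $K$ be a compact set of measurable functions, and suppose that a sequence $(f_n)$ in $K$ has no subsequence converging almost everywhere. Then $K$ has an independent family indexed by $\kk$.
\end{PropSub}
\begin{proof}
\textbf{(i).} We first pass to a subsequence whose upper and lower limits are stable. For infinite $I \subs \NN$, let
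$$u_I := \limsup_{n \in I} f_n\;,\qquad l_I := \liminf_{n \in I} f_n\;,\qquad \theta(I) := \int (u_I - l_I)\;d\mu\;.$$
If $J$ is infinite and $J \setminus I$ is finite, then $l_I \lt l_J \lt u_J \lt u_I$. Choose infinite sets $\NN = I_0 \supseteq I_1 \supseteq \cdots$ with
$$\theta(I_{k+1}) \lt \inf\{\theta(J) \mid J \subs I_k \text{ infinite}\} + 2^{-k}\;,$$
and then an infinite $I$ such that each $I \setminus I_k$ is finite. For infinite $J \subs I$ and every $k$,
$$\theta(I) \gt \theta(J) = \theta(J \cap I_k) \gt \theta(I_{k+1}) - 2^{-k} \gt \theta(I) - 2^{-k}\;.$$
So $\theta(J) = \theta(I)$, and hence $u_J = u_I$ and $l_J = l_I$ almost everywhere. As $(f_n)_{n \in I}$ does not converge almost everywhere, there are rationals $p < q$ for which
$$G := \{x \in X \mid l_I(x) < p \text{ and } u_I(x) > q\}$$
has positive measure.

\paragraph*{(ii).} Let $\J$ be a family of fewer than $\kk$ infinite subsets of $I$. We claim that there is a point $x \in G$ such that, for each $J \in \J$, both of the sets
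$$\{n \in J \mid f_n(x) < p\} \quad\text{and}\quad \{n \in J \mid f_n(x) > q\}$$
are infinite. Since $\kk$ is uncountable, we may assume that $\J$ is closed under the removal of finite sets, and it then suffices to make all these sets nonempty.

Let $\nu$ be the direct image of the restriction of $\mu$ to $G$ along the measurable map $h:G \rightarrow [0,1]^\NN$, $x \mapsto (f_n(x))_n$. For $J \in \J$, the set
$$N_J := \{z \mid z_n \gt p \text{ for all } n \in J\} \;\cup\; \{z \mid z_n \lt q \text{ for all } n \in J\}$$
is closed in $[0,1]^\NN$. At each point of $h^{-1}(N_J)$ we have $l_J \neq l_I$ or $u_J \neq u_I$, so $\nu(N_J) = 0$ by (i). By \ref{thm:closed_null}, the $N_J$ all lie in one Borel set of $\nu$-measure less than $\mu(G)$. That set cannot contain $h(G)$, and any $x \in G$ with $h(x)$ outside it is as required.

\paragraph*{(iii).} We choose points $x_\xi$ for $\xi < \kk$ by recursion, putting
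$$P_\xi^0 := \{f \in K \mid f(x_\xi) \lt p\}\;,\qquad P_\xi^1 := \{f \in K \mid f(x_\xi) \gt q\}\;.$$
We maintain the condition that $I_s := \{n \in I \mid f_n \in P[s]\}$ is infinite for every finite pattern $s$ on the indices already treated. This holds for the empty pattern. At stage $\xi$ there are at most $\max(|\xi|,\omega) < \kk$ such sets $I_s$, and we take for $x_\xi$ the point that (ii) provides for this family. The condition is preserved, so at the end every finite pattern $s$ has $P[s] \neq \emptyset$.
\end{proof}

\section{The oscillation of a closed set} \label{sec:osc}

\begin{DefSub} \label{def:Delta}
Let $K$ be a compact set of measurable functions with values in $[0,1]$. For a nonempty countable $C \subs K$, let $w_C$ be the measurable function
$$w_C(x) := \sup_{f \in C} f(x) - \inf_{f \in C} f(x)\;.$$
The \textit{oscillation} of a nonempty set $L \subs K$ is the number
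$$\Delta(L) := \sup \left\{ \int w_C\;d\mu \;\Big|\; \text{$C \subs L$ nonempty and countable} \right\} \;\in\; [0,1]\;.$$
\end{DefSub}

\begin{RemSub} \label{rem:Delta}
Since $w_C$ increases with $C$, and a countable union of countable sets is countable, this supremum is attained. Clearly $\Delta(L') \lt \Delta(L)$ when $\emptyset \neq L' \subs L$. Also $\Delta(L) = 0$ if and only if any two members of $L$ agree almost everywhere.
\end{RemSub}

\begin{PropSub} \label{thm:lower}
Let $L \subs K$ be a nonempty closed set with $\Delta(L) > 0$, and let $(Z_\sigma)_{\sigma \in \W}$ be a nonempty countable family of closed subsets of $K$, each of which meets $L$. Then there is a closed set $Y \subs L$ such that
\begin{enumerate}
\item $Y \cap Z_\sigma \neq \emptyset$ for every $\sigma \in \W$, and
\item $\Delta(Y \cap Z_\sigma) < \Delta(L)$ for some $\sigma \in \W$.
\end{enumerate}
\end{PropSub}
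\begin{proof}
By compactness, the intersection of a chain of closed sets satisfying (1) again satisfies (1). So Zorn's lemma gives a closed set $Y \subs L$ that is minimal subject to (1). Write $Y_\sigma := Y \cap Z_\sigma$.

If $V$ is a nonempty relatively open subset of $Y$, then by minimality $Y \setminus V$ misses some $Z_\sigma$, which means that $Y_\sigma \subs V$. Fix $f_0 \in Y$. Taking $V = \{f \in Y \mid |f(x) - f_0(x)| < \varepsilon/2\}$, we find that
\begin{equation} \label{eq:small}
\forall x \in X\;\;\forall \varepsilon > 0\;\;\exists \sigma \in \W \;:\quad |f(x) - f'(x)| \lt \varepsilon \quad\text{for all } f,f' \in Y_\sigma\;.
\end{equation}

Suppose that (2) fails, so that $\Delta(Y_\sigma) = \Delta(L)$ for all $\sigma$. By \ref{rem:Delta} there are nonempty countable sets $C_\sigma \subs Y_\sigma$ with $\int w_{C_\sigma}\,d\mu = \Delta(L)$. Their union $C$ is a countable subset of $L$, so $\int w_C\,d\mu \lt \Delta(L)$, while $w_C \gt w_{C_\sigma}$ everywhere. Hence $w_C = w_{C_\sigma}$ almost everywhere for each $\sigma$, and $\int w_C\,d\mu = \Delta(L) > 0$. As $\W$ is countable, there is a point $x$ at which
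$$w_{C_\sigma}(x) = w_C(x) > 0 \qquad\text{for every } \sigma \in \W\;.$$
This contradicts \eqref{eq:small} with $\varepsilon = w_C(x)/2$.
\end{proof}

\section{The bookkeeping: Words and their patterns} \label{sec:words}

In applying \ref{thm:lower} we have no control over which $\sigma$ satisfies (2). We now construct countable families of patterns for which every choice is harmless, even when countably many choices are made in succession.

\begin{DefSub} \label{def:words}
Fix an evasive set $F$ of cardinality $\kk$, and let
$$A := F \times \omega_1 \times \kk\;.$$
We write the elements of $A$ as $a = (g_a,\beta_a,\xi_a)$. By \ref{thm:k_bounds}, $|A| = \kk \lt \cc$. The Hewitt-Marczewski-Pondiczery theorem states that a product of at most $\cc$ separable spaces is separable \cite[\S 2.3]{En}, so we may fix a countable dense set $D \subs \{0,1\}^A$. We also fix an injection $e_\beta:\beta \rightarrow \NN$ for each ordinal $\beta < \omega_1$.

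A \textit{word} is a finite sequence
$$\sigma = \big((m_0^\sigma,d_0^\sigma),\dots,(m_{k-1}^\sigma,d_{k-1}^\sigma)\big)$$
of elements of $\NN \times D$, and $|\sigma| := k$ is its length. The set $\W$ of all words is countable. We write $\sigma \preceq \tau$ if $\sigma$ is an initial segment of $\tau$.
\end{DefSub}

\begin{DefSub} \label{def:catch}
Let $i < \omega_1$, $\sigma \in \W$ and $a \in A$. We say that $\sigma$ \textit{catches $a$ at stage $i$} if $\beta_a > i$ and there is an $n$ with
$$e_{\beta_a}(i) \lt n < |\sigma| \quad\text{and}\quad m_n^\sigma = g_a(n)\;.$$
In this case we put $s_{i,\sigma}(a) := d_n^\sigma(a)$, where $n$ is the least such number. This defines a pattern $s_{i,\sigma}$, possibly infinite, whose domain is the set of all $a$ caught by $\sigma$ at stage $i$.
\end{DefSub}

\begin{LemSub} \label{thm:extend}
Let $i < \omega_1$ and $\sigma \in \W$.
\begin{enumerate}
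\item If $\sigma \preceq \tau$, then $s_{i,\tau}$ extends $s_{i,\sigma}$.
\item Let $t$ be a finite pattern such that each $a \in \dom t$ has $\beta_a > i$ and $a \notin \dom s_{i,\sigma}$. Then there is a word $\tau \succeq \sigma$ such that $s_{i,\tau}$ extends $t$.
\end{enumerate}
\end{LemSub}
\begin{proof}
If $\sigma$ catches $a$, then the least $n$ in \ref{def:catch} is the same for $\tau$ as for $\sigma$. This proves (1).

For (2), let $\dom t = \{a_0,\dots,a_{r-1}\}$. By density, some $d \in D$ extends $t$. Choose $N \gt |\sigma|$ with $N \gt e_{\beta_a}(i)$ for all $a \in \dom t$. Extend $\sigma$ to a word $\tau$ of length $N + r$ in such a way that every new entry has second coordinate $d$, and
$$m_{N+l}^\tau = g_{a_l}(N + l) \qquad\text{for } l < r\;.$$
Then $\tau$ catches each $a_l$ at stage $i$. Since $\sigma$ does not, the least $n$ witnessing this is at least $|\sigma|$. Hence $s_{i,\tau}(a_l) = d(a_l) = t(a_l)$.
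\end{proof}

\begin{DefSub} \label{def:survivors}
Let $i < \omega_1$, and let $(\sigma_j)_{j < i}$ be a sequence of words. Its set of \textit{survivors} is
$$A_i := \{a \in A \mid \beta_a \gt i \text{ and } a \notin \dom s_{j,\sigma_j} \text{ for all } j < i\}\;.$$
Thus $A_0 = A$. As the sequence is prolonged we have
$$A_{i+1} = \{a \in A_i \mid \beta_a > i \text{ and } a \notin \dom s_{i,\sigma_i}\}\;,$$
and $A_i = \bigcap_{j < i} A_j$ when $i$ is a limit ordinal.
\end{DefSub}

\begin{LemSub} \label{thm:survivors}
For every $i < \omega_1$ and every sequence of words $(\sigma_j)_{j < i}$, the set $A_i$ has cardinality $\kk$.
\end{LemSub}
\begin{proof}
For $n \in \NN$, let
$$\Phi(n) := \{m_n^{\sigma_j} \mid j < i \text{ and } e_i(j) \lt n < |\sigma_j|\}\;.$$
Because $e_i$ is injective, at most $n+1$ ordinals $j < i$ have $e_i(j) \lt n$. So $\Phi$ is a slalom, and some $g \in F$ avoids it. Let $a = (g,i,\xi)$, with any $\xi < \kk$. If $\sigma_j$ caught $a$ at a stage $j < i$, we would have $g(n) = m_n^{\sigma_j} \in \Phi(n)$ for some $n$. Hence $a \in A_i$.
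\end{proof}

\section{The dichotomy and the solution of Bellow's problem}

\begin{PropSub} \label{thm:collapse}
Let $K$ be a compact set of measurable functions that has an independent family indexed by $\kk$. Then $K$ has a closed subset whose members all agree almost everywhere and which maps continuously onto $\{0,1\}^\kk$.
\end{PropSub}
\begin{proof}
By \ref{rem:normalize} we may assume that the members of $K$ take values in $[0,1]$. Since $|A| = \kk$, we may index the independent family by the set $A$ of \ref{def:words}. We construct by recursion decreasing closed sets $L_i \subs K$ and words $\sigma_i$, in such a way that $L_i$ is free over the set $A_i$ of survivors of $(\sigma_j)_{j < i}$. In particular each $L_i$ is nonempty. The construction stops if it reaches an $i < \omega_1$ with $\Delta(L_i) = 0$.

\paragraph*{(i).} We begin with $L_0 := K$. At a limit ordinal $i$ we put $L_i := \bigcap_{j < i} L_j$, which is free over $A_i$ by \ref{thm:free_basic}~(2).

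\paragraph*{(ii).} Suppose that $L_i$ is free over $A_i$ and that $\Delta(L_i) > 0$. For each word $\sigma$, let
$$Z_\sigma := P\big[\,s_{i,\sigma}|_{A_i}\big]$$
be the closed set given by the restriction of $s_{i,\sigma}$ to $A_i \cap \dom s_{i,\sigma}$. By \ref{thm:free_basic}~(1), every $Z_\sigma$ meets $L_i$. So \ref{thm:lower} provides a closed set $Y \subs L_i$ meeting every $Z_\sigma$, and a word $\sigma_i$ such that
$$L_{i+1} := Y \cap Z_{\sigma_i} \quad\text{satisfies}\quad \Delta(L_{i+1}) < \Delta(L_i)\;.$$

We must check that $L_{i+1}$ is free over $A_{i+1}$. Let $t$ be a finite pattern with $\dom t \subs A_{i+1}$. By \ref{thm:extend} there is a word $\tau \succeq \sigma_i$ such that $s_{i,\tau}$ extends both $s_{i,\sigma_i}$ and $t$. As $\dom t \subs A_i$, it follows that $Z_\tau \subs Z_{\sigma_i} \cap P[t]$. Therefore
$$\emptyset \;\neq\; Y \cap Z_\tau \;\subs\; L_{i+1} \cap P[t]\;.$$

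\paragraph*{(iii).} If the construction never stopped, then $(\Delta(L_i))_{i < \omega_1}$ would be a strictly decreasing $\omega_1$-sequence of real numbers, which is impossible. So $\Delta(L_i) = 0$ for some $i < \omega_1$, and by \ref{rem:Delta} the members of $L_i$ all agree almost everywhere. Moreover $L_i$ is free over $A_i$, and $|A_i| = \kk$ by \ref{thm:survivors}. An application of \ref{thm:free_basic}~(3) completes the proof.
\end{proof}

\begin{ThmSub} \label{thm:dichotomy}
Let $K$ be a compact set of measurable functions on a probability space. Then at least one of the following holds.
\begin{enumerate}
\item Every sequence in $K$ has a subsequence that converges almost everywhere.
\item $K$ has a closed subset whose members all agree almost everywhere and which maps continuously onto $\{0,1\}^{\covM}$.
\end{enumerate}
\end{ThmSub}
\begin{proof}
If (1) fails, then \ref{thm:indep} and \ref{thm:collapse} give (2), since $\kk = \covM$ by \ref{rem:covM}.
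\end{proof}

\begin{ThmSub} \label{thm:bellow}
Every separated compact set of measurable functions on a probability space is metrizable. On such a set, the topology of pointwise convergence and the topology of convergence in measure coincide.
\end{ThmSub}
\begin{proof}
Separation excludes the conclusion of \ref{thm:collapse}. So by \ref{thm:indep} every sequence in the set has a subsequence converging almost everywhere, and \ref{thm:criterion} applies.
\end{proof}

\begin{RemSub}
Both theorems extend to $\sigma$-finite measures, since a nonzero $\sigma$-finite measure has the same null sets as some probability measure. The second alternative in \ref{thm:dichotomy} cannot be omitted. Talagrand extended the usual measure on the power set of $\NN$ so that every non-principal ultrafilter has measure one (\cite{T2}; see also \cite{FT}). The characteristic functions of all ultrafilters then form a compact set of measurable functions, homeomorphic to $\beta\NN$. The principal ultrafilters give a sequence with no subsequence converging almost everywhere, and the others all agree almost everywhere.
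\end{RemSub}

\begin{CorSub}
Let $K$ be a compact set of measurable functions in which each class of functions agreeing almost everywhere has fewer than $2^{\omega_1}$ members. Then $K$ is compact for convergence in measure.
\end{CorSub}
\begin{proof}
The hypothesis excludes \ref{thm:dichotomy}~(2), so \ref{thm:criterion} applies.
\end{proof}

\begin{CorSub}
Let $T$ be a topological space carrying a Baire probability measure that is positive on every nonempty cozero set. Then every compact subset of $C_p(T)$ is metrizable.
\end{CorSub}
\begin{proof}
Two distinct continuous functions differ on a nonempty cozero set, so \ref{thm:bellow} applies.
\end{proof}

\section{Barycentres determined by a compact set of functionals} \label{sec:bary}

\begin{DefSub}
Let $E$ be a real Banach space. A \textit{compact norming set} for $E$ is a weak$^*$-compact set $K \subs E^*$ such that $\|v\| = \max_{\varphi \in K}|\varphi(v)|$ for all $v \in E$. The \textit{$K$-topology} on $E$ is the initial topology induced by $K$. A map $h:X \rightarrow E$ is \textit{$K$-measurable} if $\varphi \circ h$ is measurable for every $\varphi \in K$. A \textit{$K$-integral} of such a map is a vector $v \in E$ with
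$$\varphi(v) = \int \varphi \circ h\;d\mu \qquad\text{for all } \varphi \in K\;.$$
There is at most one, since $K$ separates points. A $K$-integral of the identity map of $E$ with respect to a measure on $E$ is called the \textit{barycentre} of that measure.
\end{DefSub}

\begin{ExaSub}
If $K$ is the unit ball of $E^*$, then a $K$-integral is a Pettis integral in the sense of \cite{LW}. If $Y$ is a nonempty compact Hausdorff space, then the point evaluations form a compact norming set for $C(Y)$, and $C(Y)$ with the resulting topology is $C_p(Y)$.
\end{ExaSub}

\begin{ThmSub} \label{thm:bochner}
Let $K$ be a compact norming set for $E$, and let $h:X \rightarrow E$ be $K$-measurable. Suppose that, for $\varphi,\psi \in K$, the functions $\varphi \circ h$ and $\psi \circ h$ are equal whenever they agree almost everywhere. Then $h(X)$ is norm-separable and $h$ is measurable for the norm-Borel sets. If $h$ is bounded, then it is Bochner integrable, and its Bochner integral is a $K$-integral.
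\end{ThmSub}
\begin{proof}
The set $K' := \{\varphi \circ h \mid \varphi \in K\}$ is a continuous image of $K$ in $\RR^X$, and so is a separated compact set of measurable functions. By \ref{thm:bellow} it is metrizable, and therefore $C(K')$ is separable. Since
$$\|h(x) - h(x')\| = \max_{f \in K'}|f(x) - f(x')| \qquad (x,x' \in X)\;,$$
the set $h(X)$ is isometric to a subset of $C(K')$. Its closed linear span $H$ is thus separable.

Choose a norming functional in $K$ for each vector of a countable dense subset of $H$. These countably many functionals compute the norm on $H$, so $x \mapsto \|h(x) - v\|$ is measurable for each $v \in H$. Hence $h$ is measurable for the norm-Borel sets. A bounded, separably valued, measurable map is Bochner integrable, and the Bochner integral commutes with bounded functionals.
\end{proof}

\begin{DefSub}
A Borel probability measure $\lambda$ on a topological space is \textit{$\tau$-additive} if $\lambda(\bigcup_i U_i) = \sup_i \lambda(U_i)$ for every upward-directed family of open sets $U_i$. Its \textit{support} is the complement of the union of all open null sets. The support has measure one, and each of its nonempty relatively open subsets has positive measure. We call $\lambda$ \textit{Radon} if it is inner regular with respect to compact sets.
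\end{DefSub}

\begin{CorSub} \label{thm:continuous_maps}
Let $K$ be a compact norming set for $E$, let $\lambda$ be a $\tau$-additive probability measure on a space $T$, with support $S$, and let $h:T \rightarrow E$ be continuous for the $K$-topology. Then $h(S)$ is norm-separable, and $h|_S$ is Borel for the norm. If $h|_S$ is bounded, then its Bochner integral exists and is a $K$-integral of $h$.
\end{CorSub}
\begin{proof}
Continuous real functions that agree almost everywhere agree at every point of $S$. So \ref{thm:bochner} applies to $h|_S$.
\end{proof}

\begin{ThmSub} \label{thm:radon}
Let $K$ be a compact norming set for $E$. Then every $\tau$-additive probability measure for the $K$-topology is inner regular with respect to norm-compact sets. In particular, if $Y$ is compact Hausdorff, every $\tau$-additive probability measure on $C_p(Y)$ is Radon.
\end{ThmSub}
\begin{proof}
Let $S$ be the support of the measure. It is closed in the $K$-topology, and hence in norm. By \ref{thm:continuous_maps}, applied to the identity map, $S$ is norm-separable and the two topologies have the same Borel sets on $S$. So we have a Borel probability measure on the Polish space $(S,\|\cdot\|)$, and any such measure is inner regular with respect to compact sets.
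\end{proof}

\begin{RemSub}
When $K$ is the whole dual ball, \ref{thm:radon} is a known consequence of the convex case of Bellow's problem; see \cite{To}. The set of point evaluations on $C(Y)$ is in general not convex, and for it we need \ref{thm:bellow}.
\end{RemSub}

The barycentres so obtained satisfy the unit and associativity laws of an Eilenberg-Moore algebra. We verify these by testing against functionals, as is done for Pettis integrals in \cite{LW}.

\begin{ThmSub}
Let $K$ be a compact norming set for $E$, and give $E$ the $K$-topology. For $r > 0$, let $\mathcal{P}_r$ be the set of $\tau$-additive probability measures on $E$ whose support lies in the closed ball $B_r$ of radius $r$ about the origin. Then each $\nu \in \mathcal{P}_r$ has a barycentre $c(\nu) \in B_r$, and the following hold.
\begin{enumerate}
\item $c(\delta_v) = v$ for every $v \in B_r$.
\item Let $\lambda$ be a $\tau$-additive probability measure on a space $T$, and let $\nu$ and $\nu_t$ $(t \in T)$ belong to $\mathcal{P}_r$. Suppose that, for each open $U \subs E$, the function $t \mapsto \nu_t(U)$ is lower semicontinuous and has integral $\nu(U)$. Then $t \mapsto c(\nu_t)$ is continuous, and its $K$-integral with respect to $\lambda$ is $c(\nu)$.
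\end{enumerate}
\end{ThmSub}
\begin{proof}
The barycentre exists by \ref{thm:continuous_maps}. It lies in $B_r$ because $K$ is norming, and (1) holds because $K$ separates points.

For (2), let $\psi:E \rightarrow [0,2r]$ be continuous. It is the uniform limit of the finite sums $\frac{1}{n}\sum_{k \gt 1} 1_{\{\psi > k/n\}}$. Hence $t \mapsto \int \psi\;d\nu_t$ is lower semicontinuous and has integral $\int \psi\;d\nu$. Given $\varphi \in K$, let $\varphi_r$ be its truncation to $[-r,r]$, which agrees with $\varphi$ on $B_r$. Taking $\psi = r + \varphi_r$ and $\psi = r - \varphi_r$, we find that $t \mapsto \varphi(c(\nu_t))$ is continuous and that
$$\varphi(c(\nu)) = \int \varphi_r\;d\nu = \int \left(\int \varphi_r\;d\nu_t\right) d\lambda(t) = \int \varphi(c(\nu_t))\;d\lambda(t)\;.$$
As $\varphi \in K$ was arbitrary, both assertions of (2) follow.
\end{proof}

\begin{CorSub}
Let $\lambda$ be a $\tau$-additive probability measure with support $S$ on a space $T$, let $\nu$ be a Radon probability measure on a compact Hausdorff space $Y$, and let $k:T \times Y \rightarrow \RR$ be bounded and separately continuous. Then $y \mapsto \int k(t,y)\;d\lambda(t)$ is continuous, $t \mapsto \int k(t,y)\;d\nu(y)$ is Borel on $S$, and
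$$\int_Y \int_S k(t,y)\;d\lambda(t)\,d\nu(y) = \int_S \int_Y k(t,y)\;d\nu(y)\,d\lambda(t)\;.$$
\end{CorSub}
\begin{proof}
The map $t \mapsto k(t,-)$ is bounded and continuous into $C_p(Y)$. By \ref{thm:continuous_maps} it is Bochner integrable over $S$ as a map into $C(Y)$. Its integral is the function $y \mapsto \int k(t,y)\;d\lambda(t)$, which therefore belongs to $C(Y)$. The other assertions follow on applying the bounded functional $\nu$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba}
T.~Bartoszy\'nski, \emph{Combinatorial aspects of measure and category}, Fund. Math. \textbf{127} (1987), 225--239.

\bibitem{BJ}
T.~Bartoszy\'nski and H.~Judah, \emph{Set theory: On the structure of the real line}, A K Peters, 1995.

\bibitem{BS}
T.~Bartoszy\'nski and S.~Shelah, \emph{Closed measure zero sets}, Ann. Pure Appl. Logic \textbf{58} (1992), 93--110.

\bibitem{Bl}
A.~Blass, \emph{Combinatorial cardinal characteristics of the continuum}, Handbook of set theory, Springer, 2010, pp.~395--489.

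\bibitem{En}
R.~Engelking, \emph{General topology}, Heldermann, 1989.

\bibitem{F1}
D.~H. Fremlin, \emph{Pointwise compact sets of measurable functions}, Manuscripta Math. \textbf{15} (1975), 219--242.

\bibitem{F4}
D.~H. Fremlin, \emph{Measure theory. Vol.~4: Topological measure spaces}, Torres Fremlin, 2003.

\bibitem{F5}
D.~H. Fremlin, \emph{Measure theory. Vol.~5: Set-theoretic measure theory}, Torres Fremlin, 2008.

\bibitem{FT}
D.~H. Fremlin and M.~Talagrand, \emph{A decomposition theorem for additive set-functions, with applications to Pettis integrals and ergodic means}, Math. Z. \textbf{168} (1979), 117--142.

\bibitem{IT1}
A.~Ionescu Tulcea, \emph{On pointwise convergence, compactness and equicontinuity in the lifting topology. I}, Z. Wahrscheinlichkeitstheorie und Verw. Gebiete \textbf{26} (1973), 197--205.

\bibitem{IT2}
A.~Ionescu Tulcea, \emph{On pointwise convergence, compactness, and equicontinuity. II}, Advances in Math. \textbf{12} (1974), 171--177.

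\bibitem{LW}
R.~B.~B. Lucyshyn-Wright, \emph{Algebraic theory of vector-valued integration}, Adv. Math. \textbf{230} (2012), 552--576.

\bibitem{T1}
M.~Talagrand, \emph{Solution d'un probl\`eme de A. Ionescu-Tulcea}, C. R. Acad. Sci. Paris S\'er. A \textbf{283} (1976), 975--978.

\bibitem{T2}
M.~Talagrand, \emph{Compacts de fonctions mesurables et filtres non mesurables}, Studia Math. \textbf{67} (1980), 13--43.

\bibitem{T3}
M.~Talagrand, \emph{Pettis integral and measure theory}, Mem. Amer. Math. Soc. \textbf{51} (1984), no.~307.

\bibitem{To}
A.~Tortrat, \emph{$\tau$-r\'egularit\'e des lois, s\'eparation au sens de A. Tulcea et propri\'et\'e de Radon-Nikod\'ym}, Ann. Inst. H. Poincar\'e Sect. B \textbf{12} (1976), 131--150.

\end{thebibliography}

\end{document}
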